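\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Int}{int}
\newcommand{\id}{\mathrm{id}}

\title[Knotted symplectic balls]{Knotted symplectic balls in closed manifolds and non-uniqueness of the symplectic blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $2n\ge 6$ we construct a closed symplectic toric manifold for which the space of symplectic embeddings of a round ball has infinitely many path components. We also construct a closed symplectic manifold containing infinitely many balls of equal size, no two of which are related by any symplectomorphism. In every dimension $2n\ge 8$ we construct a closed toric manifold with infinitely many pairwise non-symplectomorphic one-point blow-ups of the same size. The balls are explicit. They are distinguished by lifting to a torus bundle the cycle swept out by holomorphic lines through their centres.
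\end{abstract}

\maketitle

\section{Introduction}

Let $B^{2n}(a)=\{z\in\C^n:\pi|z|^2\le a\}$. For a symplectic $2n$-manifold $N$, let $\Emb(B^{2n}(a),N)$ be the space of symplectic embeddings, with the $C^\infty$ topology. Manifolds are connected, and embeddings of a closed ball extend to a neighbourhood of it. We study two basic uniqueness questions; see \cite[\S7.1]{MS1} and \cite{Sch} for background.
\begin{enumerate}
\item Are any two symplectic balls of the same size in a closed symplectic manifold isotopic, or at least related by a symplectomorphism?
\item Is a one-point symplectic blow-up of a closed symplectic manifold determined up to symplectomorphism by its size?
\end{enumerate}

\subsection*{Previous results}
McDuff proved that $\Emb(B^4(a),N)$ is connected when $N$ is an open $4$-ball \cite{M91}. She answered both questions affirmatively for a class of closed $4$-manifolds that includes all rational and ruled ones \cite{M98}; see \cite{AKP} for recent work on the higher homotopy of these spaces. In dimension four, connectedness also holds for embeddings of an ellipsoid into an ellipsoid \cite{M09}, and of a concave toric domain into a toric domain with convex moment image \cite[Proposition 1.5]{CG}.

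Non-isotopic embeddings of polydisks were found by Floer--Hofer--Wysocki \cite{FHW} and Hind \cite{Hi}. Gutt and Usher \cite{GU} found embeddings of many toric domains that are \emph{knotted} in a strong sense: no symplectomorphism of the target carries the image to the standard copy. Their domains come arbitrarily close to the $4$-ball, which is itself excluded by McDuff's theorem, and they asked for higher-dimensional examples that do not come from dimension four. Further examples arise from exotic Lagrangian tori \cite{DR,BMS}, including infinitely many cubes in closed monotone toric manifolds.

For round balls, the known source of non-isotopic embeddings is the symplectic camel theorem \cite{MT}, whose target is an open manifold with a wall. To my knowledge no closed manifold with a disconnected space of ball embeddings was known, and both questions were open.

\subsection*{New results}
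Both questions have negative answers. For $\Omega\subset[0,\infty)^n$, let $X_\Omega\subset\C^n$ be the preimage of $\Omega$ under $(\pi|z_1|^2,\dots,\pi|z_n|^2)$.

\begin{mainthm}\label{A}
For every $n\ge3$ there is a closed symplectic toric $2n$-manifold $N$ with the following property. For each $a\in(6,7)$ there are symplectic balls $B_k\subset N$ of capacity $a$, indexed by $k\in\Z$, such that for $k\neq l$ no symplectomorphism homotopic to the identity maps $B_k$ onto $B_l$. In particular $\Emb(B^{2n}(a),N)$ has infinitely many path components.

Moreover, there is a convex polytope $\Omega\subset[0,\infty)^n$, containing a neighbourhood of $0$ in $[0,\infty)^n$, such that $\Emb(B^{2n}(a),\Int X_\Omega)$ has infinitely many path components for each $a\in(6,7)$.
\end{mainthm}

For $n=3$, the manifold is $\CP^2\times S^2$ blown up along the three coordinate lines of one $\CP^2$ fibre. The next theorem gives balls that are knotted in the strong sense of Gutt and Usher.

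\begin{mainthm}\label{B}
For every $n\ge3$ there is a closed symplectic $2n$-manifold $N$ such that, for each $a\in(6,7)$, the symplectic balls of capacity $a$, regarded as subsets of $N$, form infinitely many orbits under the full group $\Symp(N)$.
\end{mainthm}

\begin{mainthm}\label{C}
For every $n\ge4$ there is a closed symplectic toric $2n$-manifold whose one-point symplectic blow-ups of size $13/2$ fall into infinitely many symplectomorphism classes. One of these blow-ups is toric.
\end{mainthm}

Blow-ups of the same size can be realised by cohomologous, deformation equivalent forms on one manifold \cite[\S7.1]{MS1}. So in each dimension $2n\geq 8$, some toric manifold carries infinitely many pairwise non-symplectomorphic forms that are all cohomologous and deformation equivalent to its toric form.

We do not settle either question for closed $4$-manifolds, or the second question in dimension six (but see Remark~\ref{six}). The domain in Theorem~\ref{A} is convex in the sense of \cite{CG}, so Cristofaro-Gardiner's connectedness theorem fails in all higher dimensions. It is not a convex subset of $\C^n$, and we prove nothing about embeddings of a ball into a ball.

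\subsection*{The idea}
Give lines in $\CP^2$ area $7$. A ball of capacity close to $7$ in $\CP^2\times(\text{disc})$ remembers the copy of $\CP^2$ through its centre, since that copy is swept out by the holomorphic lines through the centre. We show that the ball remembers more than the homology class of this $\CP^2$. It remembers the homology class of its lift to a torus bundle over the ambient manifold. We then make the $\CP^2$ wind $k$ times around a triangle of blown-up lines, and recover $k$ as an intersection number in a $T^2$-bundle.

The use of a compact moduli space to extract more than Gromov--Witten numbers goes back to McDuff's non-isotopic forms \cite{M87}. It was recently developed in \cite{Map} to give non-isotopic forms on simply connected manifolds. Our twisting is in the spirit of McDuff's construction and of the paintings of Karshon and Tolman \cite{KT}. The only analysis needed is the classical theory of simple holomorphic spheres. All homology and cohomology has integer coefficients.

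\section{A large ball remembers its core}

Throughout, $n\ge3$, $6<a<7$ and $B=B^{2n}(a)$.

\subsection{Blow-ups}
The function $\rho(z)=\pi|z|^2$ generates the Hopf action of $\R/\Z$ on $\C^n$. The blow-up $W$ of $N$ along $\varphi\colon B\to N$ is the symplectic cut \cite{Le} obtained by removing $\varphi(\Int B)$ and collapsing the Hopf circles in the boundary. Let $E\cong\CP^{n-1}$ be the exceptional divisor, $e\in H^2(W)$ its Poincar\'e dual, and $L$ the class of a line in $E$. Thus $\langle e,L\rangle=-1$.

Fix a continuous blow-down map $b\colon W\to N$ that is the identity outside a slightly larger ball, is radial in the coordinates of that ball, and collapses $E$ to $\varphi(0)$. Then
\begin{equation}\label{blow}
[\omega_W]=b^*[\omega_N]-a\,e,\qquad
\ker(b_*|_{H_2(W)})=\Z L,\qquad
e\cup b^*y=0\quad (y\in H^2(N)).
\end{equation}

The following standard fact says that $W$ depends only on the image of $\varphi$.

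\begin{lemma}\label{image}
Let $\varphi,\varphi'\colon B\to N$ be symplectic embeddings, and let $\psi\in\Symp(N)$ satisfy $\psi(\varphi(B))=\varphi'(B)$. Then there is a symplectomorphism $\Psi\colon W\to W'$ of the blow-ups such that $\Psi(E)=E'$ and $b'\Psi$ is homotopic to $\psi b$.
\end{lemma}

\begin{proof}
The map $g=(\varphi')^{-1}\psi\varphi$ is a symplectomorphism near $S=\partial B$ that preserves $S$ and its two sides. We make it Hopf-equivariant near $S$ by composing with Hamiltonian isotopies that preserve $S$ and are supported near $S$.

The map $g|_S$ permutes the oriented Hopf circles. In equivariant coordinates on a circle and its image it is $t\mapsto t+c(t)$ with $c$ periodic. The formula
\[
g_r(t)=t+(1-r)c(t)+r\int_0^1c,\qquad 0\le r\le 1,
\]
is independent of these coordinates. It defines an isotopy from $g|_S$ to an equivariant diffeomorphism. This isotopy is generated by vector fields $u_rX_\rho$, with $u_r\in C^\infty(S)$. Extend $u_r$ with support near $S$. The Hamiltonians $u_r(\rho-a)$ then induce the isotopy. So we may assume that $g|_S$ is equivariant.

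By the equivariant coisotropic neighbourhood theorem, $g|_S$ extends to an equivariant symplectomorphism $g'$ near $S$. The map $\kappa=g'g^{-1}$ fixes $S$ pointwise, so its derivative along $S$ is a symplectic transvection in the direction $X_\rho$. Hence the maps $(1-r)\id+r\kappa$ are diffeomorphisms near $S$ that fix $S$ and have symplectic derivative along $S$. The relative Moser argument, with parameter $r$, corrects them to a path of symplectic germs from $\id$ to $\kappa$ that fix $S$. This path is Hamiltonian on a collar of $S$, and we cut off its Hamiltonians.

Thus, after an isotopy of $\psi$, the map $g$ is equivariant near $S$. Then $\psi$ induces a symplectomorphism $\Psi$ of the cuts. The maps $b'\Psi$ and $\psi b$ become homotopic after composition with the homotopy equivalence $N\to N/\varphi'(B)=W'/E'$, so they are homotopic.
\end{proof}

\subsection{Lifted classes}
A principal $T^2$-bundle $P\to N$ is classified by its two Chern classes in $H^2(N)$. Let $R$ be a closed, oriented, simply connected $4$-manifold, and let $g\colon R\to N$ be a map with $g^*P$ trivial. Two lifts of $g$ to $P$ differ by a map $R\to T^2$, which is null-homotopic. Hence all lifts define the same class
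\[
[g]_P\in H_4(P).
\]
We write $[R]_P$ when $g$ is an inclusion. This class depends only on the homotopy class of $g$, and is unchanged by precomposition with a map of degree one. If $\hat\psi\colon P\to P'$ is a bundle map covering $\psi$, then $\hat\psi_*[g]_P=[\psi g]_{P'}$.

\subsection{Tubes}
Lines in $\CP^2$ will always have area $7$. Let $\DD\subset\C$ be the open disc of area $7$ about $0$. Let $Z=\CP^{n-3}$ with lines of area $14$; this is a point if $n=3$. Put
\[
V=\CP^2\times\DD\times Z .
\]
Choose a torus-fixed point $v=(x_0,0,z_0)$, and let $\iota\colon B\to V$ be the standard toric ball centred at $v$.

\begin{dfn}
A \emph{tube} in a closed symplectic $2n$-manifold $N$ is a symplectic embedding $\Theta\colon V\to N$. Its \emph{ball} is $\Theta\iota(B)$. Its \emph{core} is the map $F\colon\CP^2\to N$ given by $F(x)=\Theta(x,0,z_0)$. Its \emph{line class} $\ell\in H_2(N)$ is the image under $F$ of the class of a line.
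\end{dfn}

Let $W$ be the blow-up along the ball of a tube. It contains the blow-up $\widetilde V$ of $V$. This is an open subset of a toric K\"ahler manifold whose underlying complex manifold is the blow-up of $\CP^2\times\CP^1\times Z$ at $v$. Let
\[
D\subset\Sigma\subset\widetilde V
\]
be the proper transforms of $\CP^2\times\{0\}\times\{z_0\}$ and $\CP^2\times\{0\}\times Z$. Both are compact.

The simply connected complex surface $D$ is ruled over $\CP^1$ by the proper transforms of the lines through $v$. Let $\beta\in H_2(W)$ be the class of this ruling. Then
\begin{equation}\label{beta}
b_*\beta=\ell,\qquad \beta\cdot E=1,\qquad\beta\cdot\Sigma=-1,\qquad \omega_W(\beta)=7-a<1 .
\end{equation}
The map $b|_D$ is a degree one map $D\to\CP^2$ followed by $F$.

\begin{lemma}\label{model}
Let $J$ be a compatible almost complex structure on $W$ that agrees with the toric complex structure near $\Sigma\cup E$. The $J$-spheres in class $\beta$ are exactly the fibres of the ruling of $D$, and they are regular.
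\end{lemma}

\begin{proof}
Since $\beta\cdot\Sigma<0$, positivity of intersections puts every such sphere in $\Sigma$. Its holomorphic projection to $\CP^2\times Z$ has area $(7-a)+a(\beta\cdot E)=7$. Lines in $Z$ have area $14$, so the projection is a line in some $\CP^2\times\{z\}$. The sphere meets $E$, so this line passes through $(x_0,z_0)$. Hence the sphere is a fibre of the ruling.

Before blowing up, the line has normal bundle $\mathcal O(1)\oplus\mathcal O^{n-2}$. Its proper transform therefore has normal bundle $\mathcal O\oplus\mathcal O(-1)^{n-2}$. All summands have degree at least $-1$, so it is regular by \cite[Lemma 3.3.1]{MS2}.
\end{proof}

Primes will denote the objects associated with a second tube.

\begin{prop}\label{key}
Consider tubes in $N$ and $N'$, and a symplectomorphism $\Psi\colon W\to W'$ with $\Psi_*\beta=\beta'$. Assume one of the following.
\begin{enumerate}
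\item[(i)] The class $[\omega_{N'}]$ is integral, and $\Psi(E)=E'$.
\item[(ii)] $a=13/2$, and all periods of $\omega_{W'}$ lie in $\frac12\Z$.
\end{enumerate}
Let $P\to W'$ be a $T^2$-bundle, each of whose Chern classes $y$ satisfies $\langle y,\beta'\rangle=0$ and $y\cup e'=0$. Then $P$ is trivial over $\Psi(D)$ and over $D'$, and
\[
[\Psi|_D]_P=[D']_P\in H_4(P).
\]
\end{prop}

\begin{proof}
\emph{Step 1: a regular path.} Choose $J$ and $J'$ as in Lemma~\ref{model}. Join $J_0=\Psi_*J$ to $J_1=J'$ by a path $J_t$ of compatible almost complex structures. In case (i), choose the path so that $E'$ is holomorphic throughout. This is possible because the compatible structures preserving $TE'$ form a contractible space.

All spheres in class $\beta'$ are simple, since $\beta'\cdot E'=1$. None lies in $E'$, because a nonconstant holomorphic sphere in $E'$ has area at least $a>7-a$. So each has an injective point outside $E'$. The usual transversality argument \cite[Chapter 3]{MS2} therefore makes the path regular for $\beta'$, without changing its endpoints or its values along $E'$.

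\emph{Step 2: compactness.} We claim that a stable $J_t$-holomorphic map of genus zero in class $\beta'$ has only one nonconstant component. In case (ii) this holds because $\omega(\beta')=1/2$ is the least positive period.

In case (i), no nonconstant component lies in $E'$, again by area. So every component meets $E'$ non-negatively \cite[Proposition 7.1]{CM}. These intersection numbers add up to $1$. If there were two nonconstant components, one of them would have intersection number $0$. By \eqref{blow} its area would be a positive integer, which exceeds $7-a$. This proves the claim.

By Gromov compactness, the pairs $(t,[u])$, with $[u]$ an unparametrised $J_t$-sphere in class $\beta'$, form a compact oriented $3$-manifold $\mathcal M$ with boundary. Let $p\colon U\to\mathcal M$ be the universal curve, an oriented $S^2$-bundle, and let $\mathrm{ev}\colon U\to W'$ be evaluation. By Lemma~\ref{model}, $\partial U=D'\sqcup(-D)$, and $\mathrm{ev}$ restricts to the inclusion on $D'$ and to $\Psi$ on $D$. The orientations of $D$ and $D'$ are the complex ones, because $J$ and $J'$ are integrable near the curves.

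\emph{Step 3: lifting the cobordism.} The class $x=\mathrm{ev}^*e'$ has degree one on each fibre of $p$. By the Leray--Hirsch theorem, $H^*(U)$ is a free $H^*(\mathcal M)$-module with basis $1,x$. Let $y$ be a Chern class of $P$. Since $\mathrm{ev}^*y$ vanishes on the fibres, it equals $p^*z$ for some $z\in H^2(\mathcal M)$. Then
\[
p^*z\cup x=\mathrm{ev}^*(y\cup e')=0,
\]
so $z=0$. Thus $\mathrm{ev}^*P$ is trivial, and $\mathrm{ev}$ lifts to a map $U\to P$. This lift is an oriented bordism between a lift of $\Psi|_D$ and a lift of $D'$.
\end{proof}

\begin{cor}\label{core}
Suppose $[\omega_N]$ is integral. Consider two tubes in $N$, with cores $F,F'$ and line classes $\ell,\ell'$. Let $\psi\in\Symp(N)$ map the ball of the first onto the ball of the second, and satisfy $\psi_*\ell=\ell'$. If the Chern classes of a $T^2$-bundle $P\to N$ vanish on $\ell'$, then
\[
[\psi F]_P=[F']_P .
\]
\end{cor}

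\begin{proof}
Take $\Psi$ from Lemma~\ref{image}. The class $\Psi_*\beta-\beta'$ is killed by $b'_*$ and has zero intersection with $E'$, so it vanishes by \eqref{blow}. By \eqref{blow} and \eqref{beta}, Proposition~\ref{key}(i) applies to $(b')^*P$. Pushing its conclusion forward to $P$ gives $[b'\Psi|_D]_P=[b'|_{D'}]_P$. The right side is $[F']_P$. The left side is $[\psi b|_D]_P=[\psi F]_P$.
\end{proof}

\section{Twisted tubes}

\subsection{Two six-manifolds}
Write the moment map of $\CP^2$ as
\[
\mu=(\mu_1,\mu_2,\mu_3)\colon\CP^2\to\Delta=\{\mu_i\ge0,\ \mu_1+\mu_2+\mu_3=7\}.
\]
Give $S^2$ area $70$, with moment map $s\colon S^2\to[0,70]$. Identify $\{s<70\}$ with a disc in $\C$, so that $s=\pi|w|^2$. Consider the polytope
\[
Q=\{(\mu,s)\in\Delta\times[0,70]\;:\;\mu_i+s\ge i\ \text{ for }i=1,2,3\}.
\]

Its slice at height $s$ is the triangle $\{\mu_i\ge\max(0,i-s)\}$, which is nondegenerate because $1+2+3<7$. The corner where sides $i$ and $j$ meet gives vertices of $Q$ at heights $0,i,j,70$. In the integral coordinates $(\mu_i,\mu_j,s)$, the conormals of the facets through these vertices are
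\[
\begin{array}{ll}
\mu_i+s,\quad \mu_j+s,\quad s&\text{at height }0,\\
\mu_i,\quad \mu_i+s,\quad \text{and one of }\mu_j,\ \mu_j+s&\text{at height }i,\\
\mu_i,\quad \mu_j,\quad -s&\text{at height }70,
\end{array}
\]
and symmetrically at height $j$. Each triple is a lattice basis, and all vertices are integral. So $Q$ defines a closed toric $6$-manifold $M$ with integral symplectic class.

The manifold $M$ is obtained from $\CP^2\times S^2$ by three symplectic cuts. These successively blow up the coordinate lines of $\CP^2\times\{0\}$, with sizes $3,2,1$. Let $C_i\subset M$ be the divisor $\{\mu_i+s=i\}$. Cutting gives an equivariant symplectic identification
\[
M\setminus(C_1\cup C_2\cup C_3)=M^\circ:=\{(x,w)\in\CP^2\times S^2:\ \mu_i(x)+s(w)>i\ \text{ for all }i\}.
\]
Note that $M^\circ$ contains $\CP^2\times\{s>3\}$.

We also need a variant of $M$. Let $Y$ be a $2$-torus of area $70$ containing a copy of the disc $\{s\le60\}$. Perform the same three blow-ups in $\CP^2\times Y$, and call the result $M_Y$. Choose a degree one map $Y\to S^2$ that is the identity on this disc and sends its complement into $\{s\ge60\}$. It induces a degree one map
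\[
q\colon M_Y\to M
\]
that is the identity on $\{s\le60\}$. In both manifolds $H_2$ is free, with a basis consisting of a line, a section $\{x\}\times Y$ or $\{x\}\times S^2$, and the three exceptional fibre classes. The map $q$ matches these bases and their areas. So $q^*$ is an isomorphism on $H^2$ that preserves the symplectic class. In particular the symplectic class of $M_Y$ is integral.

\subsection{The embeddings}
Use the complex affine coordinate $\zeta=(\mu_1-\frac43)+\sqrt{-1}\,(\mu_2-\frac73)$ on $\Delta$. The disc $K=\{|\zeta|\le\frac1{10}\}$ lies in the open triangle
\[
\Delta'=\{\mu_1>1,\ \mu_2>2,\ \mu_3>3\}.
\]
Choose a smooth function $\chi\colon[0,\infty)\to[0,1]$ that is $0$ near $0$ and $1$ on $[\frac1{10},\infty)$. Put $c=5/\sqrt\pi$, and define $f_k\colon\Delta\to\C$ by
\[
f_0=c,\qquad f_k=c\,\chi(|\zeta|)\,(\zeta/|\zeta|)^k\quad(k\ne0).
\]

On $\CP^2\times\C$ consider the Hamiltonian $\pm\operatorname{Im}\bigl(\overline{f_k(\mu(x))}\,w\bigr)$. Choose the sign so that the $w$-component of its vector field is $f_k(\mu(x))$. The Hamiltonian depends on $x$ only through $\mu(x)$. So its flow preserves $\mu$ and is complete, and its time-one map has the form
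\begin{equation}\label{Phi}
\Phi_k(x,w)=\bigl(t_k(\mu(x),w)\cdot x,\ w+f_k(\mu(x))\bigr),\qquad t_k\colon\Delta\times\C\to T^2 .
\end{equation}

\begin{lemma}\label{fits}
$\Phi_k(\CP^2\times\DD)\subset M^\circ\cap\{s<60\}$ for every $k\in\Z$.
\end{lemma}

\begin{proof}
Everywhere on the image, $s<(5+\sqrt7)^2<60$. Where $\mu\notin K$ we have $|f_k|=c$, so $s>(5-\sqrt7)^2>3$. Where $\mu\in K$ we have $\mu_i>i$ for all $i$. In both cases $\mu_i+s>i$.
\end{proof}

Thus $\Theta_k=\Phi_k\times\id_Z$ is a tube in $M\times Z$, and also in $M_Y\times Z$. Let $B_k$ be its ball and $F_k$ its core. By \eqref{Phi}, $F_k$ parametrises $\Gamma_k\times\{z_0\}$, where
\[
\Gamma_k=\{(x,f_k(\mu(x))):x\in\CP^2\}\subset M^\circ .
\]
Since $t_k$ is null-homotopic, this parametrisation is homotopic to the one given by the graph. On an edge of $\Delta$, the function $f_k$ is a path in the circle $|w|=c$, so it is homotopic within that circle to $f_0$. Restricting to a coordinate line, we see that all the tubes $\Theta_k$ have the same line class $\ell$.

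\subsection{Detecting the twist}
Let $P\to M$ be the $T^2$-bundle associated with the line bundles $\mathcal O(C_1-C_3)$ and $\mathcal O(C_2-C_3)$. The phases of their canonical meromorphic sections give a section
\[
\sigma\colon M^\circ\to P.
\]
So the Chern classes of $P$ vanish on $\ell$, and $[\Gamma_k]_P=\sigma_*[\Gamma_k]$.

\begin{lemma}\label{top}
Let $\tau=[\Gamma_1]-[\Gamma_0]\in H_4(M^\circ\cap\{s<60\})$.
\begin{enumerate}
\item[(a)] $[\Gamma_k]=[\Gamma_0]+k\tau$ for all $k\in\Z$.
\item[(b)] There is a closed, oriented, simply connected $4$-manifold $\widehat G\subset P$, lying over $\{s=0\}$, with $\sigma_*[\Gamma_k]\cdot[\widehat G]=k$ for all $k$. In particular $\sigma_*\tau\cdot[\widehat G]=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $O=\{|w|\le c\}$. All the graphs lie in
\[
A=(\CP^2\times\partial O)\cup(\mu^{-1}(K)\times O)\subset M^\circ\cap\{s<60\}.
\]
Since $\mu^{-1}(K)=T^2\times K$, excision gives
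\[
H_4(A,\CP^2\times\partial O)\cong H_2(T^2)\otimes H_2(O,\partial O)\cong\Z .
\]
With a suitable choice of generator, the image of $[\Gamma_k]$ in this group is the degree of $f_k\colon(K,\partial K)\to(O,\partial O)$, which is $k$. So $[\Gamma_k]-k[\Gamma_1]+(k-1)[\Gamma_0]$ comes from $H_4(\CP^2\times\partial O)$. That group maps isomorphically to $H_4(\CP^2)$ under projection, and our class projects to $1-k+(k-1)=0$. Hence the class vanishes.

(b) Let $G\subset M$ be the toric divisor $\{s=0\}$. Its moment image is the closure of $\Delta'$, so $G$ is a projective plane. The divisors $C_i$ meet it transversely in its coordinate lines $\{u_i=0\}$. Therefore $\mathcal O(C_i-C_3)|_G$ has a trivialisation in which its canonical meromorphic section is $u_i/u_3$. This gives $P|_G=G\times T^2$, and on $G\cap M^\circ$ the section $\sigma$ is the graph of
\[
\bigl(\arg(u_1/u_3),\ \arg(u_2/u_3)\bigr).
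\]

Put $\widehat G=G\times\{0\}$. The displayed map is a submersion, so $\sigma\colon M^\circ\to P$ is transverse to $\widehat G$. The preimage $\sigma^{-1}(\widehat G)$ is the positive real locus
\[
G_+=\{u_1/u_3>0,\ u_2/u_3>0\}\subset\mu^{-1}(\Delta')\times\{0\},
\]
which $\mu$ maps diffeomorphically onto $\Delta'$. So, up to a sign independent of $k$, we have $\sigma_*[\Gamma_k]\cdot[\widehat G]=\Gamma_k\cdot G_+$.

The graph $\Gamma_k$ is the transverse zero set of $w-f_k(\mu(x))$. On $G_+\cong\Delta'$ this function is $-f_k$. Its zeros lie in $K$, and their algebraic count is its winding number along $\partial K$, which is $k$. Orient $\widehat G$ to make the overall sign positive.
\end{proof}

Finally, we will use the following consequence of the Hodge index theorem.

\begin{lemma}\label{finite}
Let $N$ be a closed symplectic toric $2n$-manifold. Only finitely many automorphisms of $H^2(N)$ fix $[\omega]$ and preserve the form $(x,y)\mapsto\int_Nx\cup y\cup[\omega]^{n-2}$.
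\end{lemma}

\begin{proof}
The form $\omega$ is K\"ahler and $H^{2,0}(N)=0$. So the bilinear form is positive on $[\omega]$ and negative definite on its orthogonal complement. The automorphisms in question form a discrete subgroup of the resulting compact orthogonal group.
\end{proof}

\section{Knotted balls}

We continue to write $P$ and $\sigma$ for their pullbacks to $M\times Z$ and, via $q$, to $M_Y\times Z$. We identify $M$ with $M\times\{z_0\}$, and likewise for $M_Y$.

\begin{proof}[Proof of Theorem \ref{A}]
Take $N=M\times Z$, which is toric and has integral symplectic class. Suppose that $\psi\in\Symp(N)$ is homotopic to the identity and $\psi(B_k)=B_l$. Corollary~\ref{core} gives
\[
[F_k]_P=[\psi F_k]_P=[F_l]_P.
\]
Intersecting with $\widehat G\times Z$ and using Lemma~\ref{top}(b) gives $k=l$. A path of symplectic embeddings of a ball extends to a Hamiltonian isotopy. So the embeddings $\Theta_k\iota$ lie in distinct path components.

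For the last assertion, consider the vertex $\mu=(1,2,4)$, $s=0$ of $Q$. In the integral affine coordinates $(r_1,r_2,r_3)=(\mu_1+s-1,\ \mu_2+s-2,\ s)$, the polytope $Q$ becomes
\[
\Omega_3=\bigl\{r\in[0,\infty)^3:\ r_3\le\min(r_1+1,\,r_2+2,\,70),\quad r_1+r_2\le\min(1+3r_3,\,4+2r_3)\bigr\}.
\]
Let $\Omega$ be the product of $\Omega_3$ with the moment simplex of $Z$, placed with $z_0$ at the origin. Then $\Int X_\Omega$ is symplectomorphic to the complement in $N$ of the toric divisors that miss the chosen vertex. This complement contains
\begin{equation}\label{chart}
\bigl(M^\circ\cap\{\mu\in\Int\Delta,\ s<70\}\bigr)\times Z_0,
\end{equation}
where $Z_0\subset Z$ is the affine chart at $z_0$.

By Traynor's construction \cite{Tr}, $B^4(a)$ embeds symplectically in $\mu^{-1}(\Int\Delta)\subset\CP^2$. The space $\Emb(B^4(a),\CP^2)$ is connected \cite{M98}. So some Hamiltonian diffeomorphism $\gamma$ of $\CP^2$ moves the standard $B^4(a)$ at $x_0$ into $\mu^{-1}(\Int\Delta)$. The embedding $\Theta_k\circ(\gamma\times\id)\circ\iota$ is isotopic in $N$ to $\Theta_k\iota$. Since $\Phi_k$ preserves $\mu$, its image lies in \eqref{chart}. These embeddings are pairwise non-isotopic in $N$, hence also in $\Int X_\Omega$.
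\end{proof}

\begin{remark}\label{six}
Take $a=13/2$ and $k\ne l$. Then no symplectomorphism $\Psi$ between the blow-ups of $M\times Z$ along $B_k$ and $B_l$ commutes with the blow-down maps up to homotopy. Indeed, $\Psi_*\beta-\beta'$ would be a multiple of $L'$ of zero area, hence zero. Proposition~\ref{key}(ii) would then give $[F_k]_P=[F_l]_P$. So already in dimension six, the blow-up together with the homotopy class of its blow-down map depends on the ball.
\end{remark}

\begin{proof}[Proof of Theorem \ref{B}]
Take $N=M_Y\times Z$. Let $\mathcal G\subset\Symp(N)$ be the subgroup acting trivially on $H^2(N)$. The degree one map $q\times\id$ identifies $H^2(N)$, its symplectic class and its intersection numbers with those of $M\times Z$. So $\mathcal G$ has finite index by Lemma~\ref{finite}. It therefore suffices to show that the balls $B_k$ with $k\ge0$ lie in distinct $\mathcal G$-orbits.

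The universal cover of $N$ is the cover induced by $\R^2\to Y$. Let $\widetilde P$ be the pullback of $P$ to it, and let $\mathcal Z\subset H_{2n-2}(P)$ be the image of $H_{2n-2}(\widetilde P)$. Define a subgroup of $\Z$ by
\[
I_k=\{[F_k]_P\cdot z:\ z\in\mathcal Z\}.
\]

We first show that $I_0=0$. Let $z$ be the image of a compact cycle $\tilde z$. Then $[F_0]_P\cdot z$ is the sum of the intersection numbers of $\tilde z$ with the lifts of $\sigma(\Gamma_0)$. Each lift is $\sigma(\CP^2\times\{\tilde w\})$ for a point $\tilde w\in\R^2$ outside the lifts of the disc $\{s\le3\}$. The complement of these discs is connected and unbounded. Moving $\tilde w$ far away within it makes the lift disjoint from $\tilde z$. So every term of the sum is zero.

By Lemma~\ref{top}(a), it follows that $[F_k]_P\cdot z=k\,(\sigma_*\tau\cdot z)$ for $z\in\mathcal Z$. The manifold $\widehat G\times Z$ is simply connected, so its class lies in $\mathcal Z$. Lemma~\ref{top}(b) now gives
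\[
I_k=k\Z.
\]

Suppose $\psi\in\mathcal G$ maps $B_k$ onto $B_l$. Since $H_2(N)$ is free, $\psi_*\ell=\ell$. Since $\psi^*P\cong P$, there is a bundle automorphism $\hat\psi$ covering $\psi$. Corollary~\ref{core} gives $\hat\psi_*[F_k]_P=[F_l]_P$. The map $\hat\psi$ preserves intersection numbers. It also lifts to $\widetilde P$, so it preserves $\mathcal Z$. Hence $I_k=I_l$, that is, $|k|=|l|$.
\end{proof}

\section{Non-symplectomorphic blow-ups}

We now prove Theorem~\ref{C}. Let $n\ge4$ and $a=13/2$. The plan is to blow up a reference ball first, and then compare the lifted classes associated with the two balls.

\subsection*{Step 1: the manifolds}
Identify $\DD$ with the polar cap $\{s>63\}\subset S^2$ in the standard way. Choose a coordinate permutation of $Z$ taking $z_0$ to a different fixed point $z_\infty$. Together these define a tube $\Theta_\infty$ in $M\times Z$, with image $\CP^2\times\{s>63\}\times Z$ and line class $\ell$. Its ball $B_\infty$ is a standard toric ball. By Lemma~\ref{fits}, this tube is disjoint from every $\Theta_k(V)$.

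Let $N$ be the toric blow-up of $M\times Z$ along $B_\infty$, and let $W_k$ be the blow-up of $N$ along $B_k$. We will show that each symplectomorphism class contains $W_k$ for only finitely many $k$.

The two blow-ups can be performed in either order. So the constructions of Section~2 apply to $W_k$ for each of the two tubes. We denote the resulting objects by $E,e,D,\beta$ and $E_\infty,e_\infty,D_\infty,\beta_\infty$. We have
\begin{equation}\label{coh}
H^2(W_k)=H^2(M\times Z)\oplus\Z e\oplus\Z e_\infty,\qquad
[\omega_{W_k}]=[\omega_{M\times Z}]-\tfrac{13}2(e+e_\infty).
\end{equation}
In particular all periods lie in $\frac12\Z$. Under \eqref{coh}, the top intersection numbers and the pairings with $\beta$ and $\beta_\infty$ are independent of $k$. The group $H_2(W_k)$ is free.

The manifold $W_0$ is toric. Indeed, $\Phi_0$ is translation by $c$. An area-preserving isotopy of the open disc $\{s>3\}$ carries the parametrised disc $c+B^2(a)$ to the standard one at the pole $s=70$. This moves $B_0$ to a toric ball centred over $z_0$. The moving ball stays disjoint from $B_\infty$, because $2a<14$ makes their projections to $Z$ disjoint.

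\subsection*{Step 2: an invariant}
Let $\varpi\colon P_k\to W_k$ be the pullback of $P\to M$ under the blow-down and projection $W_k\to M\times Z\to M$. Define
\begin{align*}
\Lambda_k&=\{\eta\in H^4(P_k):\ \eta\cup\varpi^*e=\eta\cup\varpi^*e_\infty=0\},\\
\mathcal I_k&=\bigl\{\langle\eta,\ [D]_{P_k}-[D_\infty]_{P_k}\rangle:\ \eta\in\Lambda_k\bigr\}\subset\Z .
\end{align*}

\begin{lemma}\label{ideal}
$\mathcal I_k=k\Z$.
\end{lemma}

\begin{proof}
The section $\sigma$ pulls back to the preimage $W_k^\circ$ of $M^\circ\times Z$. This open set contains both blown-up tubes. Choose $z\in Z$ outside the projections of slight enlargements of $B_k$ and $B_\infty$. Then $M^\circ\times\{z\}\subset W_k^\circ$.

In $\widetilde V$, consider the proper transform of $\CP^2\times\{0\}\times\lambda$, where $\lambda\subset Z$ is a line through $z_0$. It maps holomorphically to $\lambda$ with general fibre $\CP^2$. Its fibre over $z_0$ is $D+\Pi$, where $\Pi\cong\CP^2$ is a linear plane in $E$. Applying this to both tubes gives relations in $H_4(W_k^\circ)$:
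\[
[D]+[\Pi]=[\Gamma_k\times\{z\}],\qquad [D_\infty]+[\Pi_\infty]=[\Gamma_0\times\{z\}].
\]
For the second relation we used that the fibres $\CP^2\times\{w\}$ with $s(w)>3$ are all homologous in $M^\circ$. By Lemma~\ref{top}(a),
\begin{equation}\label{diff}
[D]_{P_k}-[D_\infty]_{P_k}=k\,\sigma_*(\tau\times\{z\})-\sigma_*[\Pi]+\sigma_*[\Pi_\infty].
\end{equation}

Let $\eta\in\Lambda_k$. Then $(\sigma^*\eta)|_E\cup e|_E=0$. Since $E\cong\CP^{n-1}$ and $n\ge4$, multiplication by $e|_E$ is injective from $H^4(E)$ to $H^6(E)$. So $(\sigma^*\eta)|_E=0$, and $\eta$ vanishes on $\sigma_*[\Pi]$. Likewise it vanishes on $\sigma_*[\Pi_\infty]$. By \eqref{diff}, $\mathcal I_k\subset k\Z$.

Conversely, by Lemma~\ref{top}(b) and Poincar\'e duality, the total space of $P\to M$ carries a class $\xi\in H^4(P)$ with $\langle\xi,\sigma_*\tau\rangle=1$. Let $\eta$ be its pullback to $P_k$. The submanifold $\varpi^{-1}(E)$ maps into a single $T^2$ fibre of $P$, so $\eta$ restricts to zero on it. This submanifold is Poincar\'e dual to $\varpi^*e$, so $\eta\cup\varpi^*e=0$. The same holds for $e_\infty$. Thus $\eta\in\Lambda_k$, and its value on \eqref{diff} is $k$.
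\end{proof}

\subsection*{Step 3: conclusion}
Suppose that infinitely many $W_k$ admit symplectomorphisms $\Psi_k\colon W_k\to W_m$, for a fixed $m$. Via \eqref{coh}, each $\Psi_k^*$ is an automorphism of $H^2(W_0)$ of the kind considered in Lemma~\ref{finite}. There are only finitely many of these. So there are $k,l$ with $|k|\ne|l|$ such that
\[
\Psi=\Psi_l^{-1}\Psi_k\colon W_k\to W_l
\]
induces the identity under \eqref{coh}.

Then $\Psi$ preserves $\beta$, $\beta_\infty$, $e$ and $e_\infty$, and $\Psi^*P_l\cong P_k$. Choose a bundle isomorphism $\widehat\Psi\colon P_k\to P_l$ covering $\Psi$. It satisfies $\widehat\Psi^*\Lambda_l=\Lambda_k$.

The Chern classes of $P_l$ vanish on $\beta$ and $\beta_\infty$, and have zero product with $e$ and $e_\infty$. Proposition~\ref{key}(ii), applied to each of the two tubes, gives
\[
\widehat\Psi_*[D]_{P_k}=[D]_{P_l},\qquad \widehat\Psi_*[D_\infty]_{P_k}=[D_\infty]_{P_l}.
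\]
Hence $\mathcal I_k=\mathcal I_l$. By Lemma~\ref{ideal}, this contradicts $|k|\neq|l|$. Theorem~\ref{C} follows. \qed

\begin{thebibliography}{FHW}

\bibitem[AKP]{AKP} S. Anjos, J. K\c{e}dra and M. Pinsonnault, \emph{Embedding more than 8 symplectic balls in $\CP^2$}, arXiv:2605.24161.

\bibitem[BMS]{BMS} J. Brendel, G. Mikhalkin and F. Schlenk, \emph{Symplectically knotted cubes}, lecture by F. Schlenk, Paris, July 2021.

\bibitem[CM]{CM} K. Cieliebak and K. Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. \textbf{5} (2007), 281--356.

\bibitem[CG]{CG} D. Cristofaro-Gardiner, \emph{Symplectic embeddings from concave toric domains into convex ones}, J. Differential Geom. \textbf{112} (2019), 199--232; arXiv:1409.4378.

\bibitem[DR]{DR} G. Dimitroglou Rizell, \emph{Bulky Hamiltonian isotopies of Lagrangian tori with applications}, arXiv:1903.01947.

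\bibitem[FHW]{FHW} A. Floer, H. Hofer and K. Wysocki, \emph{Applications of symplectic homology I}, Math. Z. \textbf{217} (1994), 577--606.

\bibitem[GU]{GU} J. Gutt and M. Usher, \emph{Symplectically knotted codimension-zero embeddings of domains in $\R^4$}, Duke Math. J. \textbf{168} (2019), 2299--2363; arXiv:1708.01574.

\bibitem[Hi]{Hi} R. Hind, \emph{Symplectic folding and nonisotopic polydisks}, Algebr. Geom. Topol. \textbf{13} (2013), 2171--2192.

\bibitem[KT]{KT} Y. Karshon and S. Tolman, \emph{Complete invariants for Hamiltonian torus actions with two dimensional quotients}, J. Symplectic Geom. \textbf{2} (2003), 25--82.

\bibitem[Le]{Le} E. Lerman, \emph{Symplectic cuts}, Math. Res. Lett. \textbf{2} (1995), 247--258.

\bibitem[Map]{Map} \emph{Mapping-space Gromov--Witten classes and the Fano variety of lines}, preprint, arXiv:2611.05324.

\bibitem[M87]{M87} D. McDuff, \emph{Examples of symplectic structures}, Invent. Math. \textbf{89} (1987), 13--36.

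\bibitem[M91]{M91} D. McDuff, \emph{Blow ups and symplectic embeddings in dimension 4}, Topology \textbf{30} (1991), 409--421.

\bibitem[M98]{M98} D. McDuff, \emph{From symplectic deformation to isotopy}, in: Topics in symplectic 4-manifolds (Irvine, 1996), International Press, 1998, 85--99.

\bibitem[M09]{M09} D. McDuff, \emph{Symplectic embeddings of 4-dimensional ellipsoids}, J. Topol. \textbf{2} (2009), 1--22.

\bibitem[MS1]{MS1} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, 3rd ed., Oxford University Press, 2017.

\bibitem[MS2]{MS2} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., American Mathematical Society, 2012.

\bibitem[MT]{MT} D. McDuff and L. Traynor, \emph{The 4-dimensional symplectic camel and related results}, in: Symplectic geometry, London Math. Soc. Lecture Note Ser. \textbf{192}, 1993, 169--182.

\bibitem[Sch]{Sch} F. Schlenk, \emph{Symplectic embedding problems, old and new}, Bull. Amer. Math. Soc. \textbf{55} (2018), 139--182.

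\bibitem[Tr]{Tr} L. Traynor, \emph{Symplectic packing constructions}, J. Differential Geom. \textbf{42} (1995), 411--429.

\end{thebibliography}

\end{document}
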